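# The sharp interface limit of Model H and of the Giacomin–Lebowitz equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the Navier–Stokes/Cahn–Hilliard system (Model H) converge to the Navier–Stokes/Mullins–Sekerka flow for as long as the latter is smooth. The result covers the classical model and the nonlocal model with degenerate mobility and logarithmic potential studied by Frigeri, Grasselli and Rocca. Without the fluid, it proves the Mullins–Sekerka limit derived formally by Giacomin and Lebowitz. It holds in every dimension $N\ge2$, requires only that the initial data and their energies converge, and gives the optimal rate in space-time $L^1$.

## 1. The result

### 1.1 The diffuse models

Let $\Omega$ be a flat torus or a bounded smooth domain, of dimension $N\ge2$. Model H is

$$
\partial_tu+v\cdot\nabla u=\operatorname{div}(m(u)\nabla\mu),\qquad
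\partial_tv+v\cdot\nabla v-\nu\Delta v+\nabla\pi=-u\nabla\mu,\qquad \operatorname{div}v=0, \tag{1}
$$

with $\nu>0$ and with no-flux and no-slip boundary conditions. The chemical potential $\mu$ is the variation of a free energy $E_\varepsilon(u)=\int_\Omega e\,dx$ with wells at $\pm b$. The mobility $m$ is bounded and Lipschitz, and $m(b)=m(-b)=:\bar m$. We treat two cases.

**Local case.** Here $m\ge c>0$ and
$$e=\tfrac\varepsilon2|\nabla u|^2+\varepsilon^{-1}W(u),\qquad \mu=-\varepsilon\Delta u+\varepsilon^{-1}W'(u).$$
The potential $W$ is $C^2$ on an open interval containing $[-b,b]$, in which $u$ takes its values. It satisfies $W(\pm b)=0$ and $W(a)\ge c(|a|-b)^2$. The quartic and logarithmic potentials are included. The surface tension is $\sigma=\int_{-b}^b\sqrt{2W}$.

**Nonlocal case** [FGR, GL2]. Here $m(a)\ge c(1-a^2)$ may degenerate. Let $J\in C_c^2(B_1)$ be a radial probability density with $J(0)>0$, and put $J_\varepsilon=\varepsilon^{-N}J(\cdot/\varepsilon)$. For $\beta>1$ let
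$$f(a)=\tfrac1{2\beta}\big[(1+a)\log(1+a)+(1-a)\log(1-a)\big],\qquad W(a)=f(a)-\tfrac12a^2-\text{const},$$
normalized so that $\min W=0$. The wells solve $b=\tanh\beta b$, and $W''(b)>0$. With $a_\varepsilon=J_\varepsilon*1$, where convolutions are taken over $\Omega$,
$$\varepsilon e(x)=W(u(x))+\tfrac14\int_\Omega J_\varepsilon(x'-x)(u(x')-u(x))^2dx',\qquad \varepsilon\mu=f'(u)-(1-a_\varepsilon)u-J_\varepsilon*u .$$
If $\Omega$ has a boundary we assume $\beta<2$, which is what hypothesis (A4) of [FGR] amounts to as $\varepsilon\to0$.

Let $\bar J$ be the one-dimensional marginal of $J$. There is an odd $C^1$ function $q$ with $q'>0$, $q(\pm\infty)=\pm b$ and $f'(q)=\bar J*q$ [GL2, Proposition 4.2]. The surface tension is [GL2, (3.13)]
$$\sigma=\tfrac12\iint r\bar J(r)\,q(s+r)q'(s)\,ds\,dr .$$

**Weak solutions.** A weak solution has
$$u\in C([0,T];L^2)\cap L^2(0,T;H^1),\quad \mu\in L^2(0,T;H^1),\quad v\in C_w([0,T];L^2)\cap L^2(0,T;H^1_0).$$
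The formula for $\mu$ holds a.e., with $u(t)\in H^2$ for a.e. $t$ in the local case. System (1) holds against Lipschitz test functions, which for the momentum equation are solenoidal and vanish on $\partial\Omega$. Finally, for a.e. $t$,
$$\tfrac12\|v(t)\|_2^2+E_\varepsilon(u(t))+\int_0^t\!\!\int_\Omega\big(m(u)|\nabla\mu|^2+\nu|\nabla v|^2\big)\le\tfrac12\|v_0\|_2^2+E_\varepsilon(u_0). \tag{2}$$
For existence when $N=2,3$, see [A, Bo] in the local case and [FGR, Theorem 3] in the nonlocal case.

The *fluid-free* version of any statement is obtained by setting the velocities to zero and deleting the momentum equations. Then (1) is the Cahn–Hilliard equation or the Giacomin–Lebowitz equation. The latter, with $m=\beta(1-u^2)$, is the hydrodynamic limit of Kawasaki dynamics with a Kac potential [GL1].

### 1.2 The limit and the theorem

Let $\Gamma_t\Subset\Omega$ be a nonempty closed hypersurface separating two phases $\Omega^\pm(t)$, and let $\chi=\pm b$ in $\Omega^\pm(t)$. Let $\kappa$ be the sum of the principal curvatures, positive when $\Omega^+$ is a ball. The Navier–Stokes/Mullins–Sekerka system is, in weak form and with the same boundary conditions,

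$$
\begin{gathered}
\partial_t\chi+\bar v\cdot\nabla\chi=\bar m\Delta\bar\mu,\qquad 2b\bar\mu=\sigma\kappa\ \text{ on }\Gamma_t,\\
\partial_t\bar v+\bar v\cdot\nabla\bar v-\nu\Delta\bar v+\nabla\bar\pi=-\chi\nabla\bar\mu,\qquad\operatorname{div}\bar v=0.
\end{gathered}\tag{3}
$$

We call a solution *smooth* if $\Gamma_t$ evolves smoothly on $[0,T]$ and $\bar\mu,\bar v$ are Lipschitz on $\overline\Omega\times[0,T]$. For local well-posedness see [AW, ES].

**Theorem 1.** *Fix a smooth solution of (3) on $[0,T]$. In both the local and the nonlocal case there are $\delta_0,c,C>0$ such that every weak solution of (1) with*
$$\delta:=\varepsilon+\|u_0-\chi(0)\|_1+\|v_0-\bar v(0)\|_2+\big(E_\varepsilon(u_0)-\sigma|\Gamma_0|\big)_+\le\delta_0$$
*satisfies*
$$
\begin{aligned}
\int_0^T\|u-\chi\|_1\,dt&+\operatorname*{ess\,sup}_{[0,T]}\big(\|u-\chi\|_1^2+\|v-\bar v\|_2^2\big)\\
&+\int_0^T\!\!\int_\Omega\big(m(u)|\nabla(\mu-\bar\mu)|^2+|\nabla(v-\bar v)|^2\big)\le C\delta .
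\end{aligned}
$$
*Moreover, for a.e. $t$, we have $|E_\varepsilon(u(t))-\sigma|\Gamma_t||\le C\sqrt\delta$ and $\|u(t)-\chi(t)\|_1\ge c\varepsilon$. The fluid-free version also holds.*

If $u_0$ is the standard transition profile around $\Gamma_0$ and $v_0=\bar v(0)$, then $\delta=O(\varepsilon)$ (see the end of Section 3). The space-time $L^1$ error is then exactly of order $\varepsilon$.

### 1.3 Previous results and what is new

*Model H.* Subsequential convergence to varifold solutions is proved in [AR, AL]. Convergence to the smooth solution was known for the Stokes/Cahn–Hilliard system in two dimensions, for short times and well-prepared data (Abels and Marquardt [AM]). Abels, Fei, Liu and Moser [AFLM] treat Navier–Stokes/Allen–Cahn. They describe the corresponding problem for Model H as open for more than two decades, and announce work on it by asymptotic expansions. Theorem 1 solves this problem for constant viscosity.

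*The nonlocal equation.* The Mullins–Sekerka limit is Statement 2 of Giacomin and Lebowitz [GL2], obtained by formal asymptotics. The energies $\Gamma$-converge [AB], and Orlandi [O] proved a two-dimensional spectral estimate as a step towards the dynamical limit. I know of no earlier proof of that limit, with or without the fluid.

*The local Cahn–Hilliard equation.* Alikakos, Bates and Chen [ABC] proved convergence for data matching a high-order approximate solution; see also [CCO]. General data lead to varifold solutions [Ch]. Fischer, Hensel, Laux and Simon [FHLS] proved weak–strong uniqueness for the limit flow when $N=2,3$. Even for this equation, a rate for general data appears to be new.

We do not treat unequal densities or viscosities, or contact of $\Gamma_t$ with $\partial\Omega$.

### 1.4 The method

The relative energy method works for Allen–Cahn dynamics [FLS]. For conserved dynamics it produces an error $\|u-\chi\|_1$. This error is linear in the displacement of the interface, whereas the relative energy is quadratic, so Gronwall's lemma does not close. In [FHLS] the sharp interface analogue is overcome by showing that the weak interface is a graph.

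We instead keep the linear error and estimate it by duality with the linearized Mullins–Sekerka flow. That flow is of third order, and every linear error turns out to be of lower order, so it gains a small factor on short time intervals. Neither matched expansions nor regularity of the diffuse interface are needed.

The nonlocal case also needs a quantitative substitute for the Modica–Mortola identity. We build one from the translates of $q$, in the spirit of the nonlocal calibrations of [CEF].

## 2. Notation and standard tools

Constants depend only on the model, on $\Omega$ and on the limit solution, and $\varepsilon$ is small. We often omit $t$.

Choose $\rho>0$ small and a smooth function $d(x,t)$ with the sign of $\chi$. It equals the signed distance to $\Gamma_t$ within distance $4\rho$, and $|d|\ge4\rho$ elsewhere. Put $n=\nabla d$, so that $\kappa=-\Delta d$ on $\Gamma$. In the tube we write $x=y+sn(y)$ with $y\in\Gamma$. Then $dx=j\,dy\,ds$ with $j=1+O(|s|)$.

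Fix a smooth $\theta=\theta(d)\in[0,1]$ that vanishes for $|d|\ge\rho$ and satisfies $1-\theta\asymp d^2$. Set
$$w=u-\chi,\qquad h(y)=\int\theta(s)\,w(y,s)\,ds .$$
We use the norms
$$\|w\|_*=\sup_{\|\zeta\|_{C^1}\le1}\int w\zeta,\qquad
\|\zeta\|_\sharp=\|\zeta\|_1+\Big\|\int_{-\rho}^\rho|\zeta(\cdot,s)|\,ds\Big\|_{L^2(\Gamma)}\le C\|\zeta\|_2 .$$
Fix $p=4N+4$.

**Harmonic extension** (see [T, Chapter 7, §§11–12]). Let $\mathcal HF$ be harmonic in $\Omega\setminus\Gamma$, equal to $F$ on $\Gamma$, with zero normal derivative on $\partial\Omega$. Define $\Lambda$ by
$$\int_\Omega\nabla\mathcal HF\cdot\nabla\zeta=\int_\Gamma\zeta\,\Lambda F .$$
It is a classical pseudodifferential operator with principal symbol $2|k|$. We use the Schauder bound $\|\mathcal HF\|_{\rm Lip}\le C\|F\|_{C^{3/2}}$. We also use the $L^2$ bound for the nontangential maximal function, which gives
$$\int_\Omega|\zeta\,\mathcal HF|\le C\|\zeta\|_\sharp\|F\|_2. \tag{4}$$

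Write $H_sF=\mathcal HF(\cdot,s)$. For $0<|s|\le\rho$ the families $H_s$, $\partial_sH_s$ and $sH_s$ are bounded in the pseudodifferential operators of orders $0$, $1$ and $-1$. Interpolation gives
$$\|H_sF\|_{H^{1/4,p}}\le C|s|^{-1/4}\|F\|_p,\qquad \|H_sF-F\|_{H^{-3/4,p}}\le C|s|^{3/4}\|F\|_p .$$
Since $(N-1)/p<1/4$, we have $H^{1/4,p}(\Gamma)\subset L^\infty$ and $BV(\Gamma)\subset H^{3/4,p'}$. Using the maximum principle outside the tube, we obtain
$$|\mathcal HF|\le C|d|^{-1/4}\|F\|_p,\qquad\Big|\int_\Gamma\zeta\,(H_sF-F)\Big|\le C|s|^{3/4}\|\zeta\|_{BV(\Gamma)}\|F\|_p. \tag{5}$$

**Maximal regularity.** We use maximal $L^p$ regularity on bounded time intervals for the Stokes system [S]. We also use it for $\partial_t+P(t)$ on a closed manifold, where $P(t)$ is a classical operator of order three with positive principal symbol, depending smoothly on $t$ ([BSS] and [PS]). For zero initial data, the solutions are bounded in $W^{2-2/p,p}(\Omega)\subset C^{3/2}$ and in $W^{3-3/p,p}(\Gamma)$, respectively. The constants are uniform over subintervals of $[0,T]$.

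## 3. Calibration of the energies

In each case we define below a Lipschitz function $g(a)\asymp(b-|a|)_+$. Fix a time at which $E_\varepsilon(u)$ is finite, $u,\mu\in H^1$, and the formula for $\mu$ holds.

**Proposition 2.** *There is an excess functional $\mathcal X=\mathcal X(u)\ge\varepsilon$ with the following properties.*

*(i) There is $\hat u\in H^1$ with $|\hat u|\le b$ such that $\Pi:=\varepsilon\nabla\hat u-g(\hat u)n$ satisfies*
$$\int\big(|u-\hat u|^2+|\Pi|^2+d^2g(\hat u)^2\big)\le C\varepsilon\mathcal X.$$

*(ii) The energy satisfies*
$$E_\varepsilon(u)=\mathcal X+\sigma|\Gamma|-\frac\sigma{2b}\int w\operatorname{div}(\theta n)+O(\sqrt{\varepsilon\mathcal X}).$$

*(iii) For $\xi\in C^{3/2}\cap H^2(\Gamma)$, put $\Xi=\xi(y)\theta(s)$ and $B=\Xi n$. Then*
$$\int\mu\,B\cdot\nabla u=\sigma\int_\Gamma\kappa\xi-\frac\sigma{2b}\int_\Gamma h\,\Delta_\Gamma\xi+O\big((\mathcal X+\|w\|_1)\|\xi\|_{C^{3/2}}+\mathcal X\|\Delta_\Gamma\xi\|_2\big).$$

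### 3.1 Reductions common to both cases

We will take
$$\mathcal X=\varepsilon+\int\big(\theta k+(1-\theta)e\big)$$
for a density $k$ with $0\le k\le Ce$. Thus $\int(k+d^2e)\le C\mathcal X$. Write $W_o=W\,1_{\{|a|>b\}}$.

Assume (i). Integrating $g(\hat u)=\varepsilon\partial_s\hat u-\Pi\cdot n$ along normal lines, and using the weight $d^2$ outside the tube, gives
$$\omega:=|u-\hat u|+g(\hat u)\ge c\,\big||u|-b\big|,\qquad\|\omega\|_\sharp\le C\sqrt{\varepsilon\mathcal X}. \tag{6}$$
Together with (i), this implies
$$\varepsilon^{-1}\int(\varepsilon+d^2)\,g(u)^2\le C\mathcal X. \tag{7}$$

For (ii) it suffices to find $L(x,a)$, uniformly Lipschitz in $a$, such that
$$\int\theta(e-k)=\int L(x,u),\qquad L(x,-b)=0,\qquad L(x,b)=-\sigma\operatorname{div}(\theta n)+O(\varepsilon). \tag{8}$$
Indeed, then $L(x,u)=\frac{u+b}{2b}L(x,b)+O(\omega)$, and $-\int_{\Omega^+}\operatorname{div}(\theta n)=|\Gamma|$.

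For (iii), normalize $\|\xi\|_{C^{3/2}}\le1$ and set
$$Y=\theta j^{-1}(\mathrm{Id}+s\nabla n(y))\nabla_\Gamma\xi(y).$$
Then $Y\cdot n=0$ and $|Y-\nabla\Xi|\le C|d|$. In normal coordinates,
$$\int Y\cdot\nabla U\,dx=-\iint\theta\,U\,\Delta_\Gamma\xi\,dy\,ds .$$
The integral $\int\theta(\chi+b)\,ds$ does not depend on $y$. It therefore suffices to find $U$ on the tube such that
$$\Big\|U-\frac\sigma{2b}(u+b)\Big\|_\sharp\le C\mathcal X,\qquad\int\mu B\cdot\nabla u=\sigma\int_\Gamma\kappa\xi+\int Y\cdot\nabla U+O(\mathcal X+\|w\|_1). \tag{9}$$

### 3.2 The local case

Let $g=\sqrt{2W}\,1_{[-b,b]}$, $\Phi(a)=\int_{-b}^ag$ and $U=\Phi(u)$. Set
$$\Pi_0=\varepsilon\nabla u-g(u)n,\qquad\varepsilon k=\tfrac12|\Pi_0|^2+W_o(u).$$
Property (i) holds with $\hat u$ the truncation of $u$ to $[-b,b]$. In the tube we have the Modica–Mortola identity $e=k+n\cdot\nabla U$. Hence (8) holds with $L=-\Phi(a)\operatorname{div}(\theta n)$.

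The stress $\mathbb T=\varepsilon\nabla u\otimes\nabla u-e\,\mathrm{Id}$ satisfies $\operatorname{div}\mathbb T=-\mu\nabla u$. Substituting $\varepsilon\nabla u=g(u)n+\Pi_0$ and using $\nabla^2d\,n=0$, we get
$$\mathbb Tn=\varepsilon^{-1}g(u)\Pi_0+O(k),\qquad\mathbb T:\nabla^2d=-\Delta d\;n\cdot\nabla U+O(k).$$
Therefore
$$\int\mu B\cdot\nabla u=\varepsilon^{-1}\int g(u)\Pi_0\cdot\nabla\Xi-\int\Xi\,\Delta d\;n\cdot\nabla U+O(\mathcal X).$$
By (7), replacing $\nabla\Xi$ by $Y$ costs $O(\mathcal X)$, and $\varepsilon^{-1}g(u)\Pi_0\cdot Y=Y\cdot\nabla U$. After an integration by parts, the second term is $\sigma\int_\Gamma\kappa\xi+O(\|w\|_1)$. With (6), this proves (9).

### 3.3 The nonlocal case

**The profile.** We have $f''(q)q'=\bar J*q'$ and $f''(q)\asymp1$. Since $\bar J$ is positive near $0$, iterating this identity gives $q'(s)\ge c\int_{s-1}^{s+1}q'$. Differentiating the identity then gives $|q''|\le Cq'$. Hence
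$$q'(s)\le C\int_s^{s+1}q'\le C(b-q(s)).$$
Conversely, for large $s$,
$$c(b-q)\le|W'(q)|=|\bar J*q-q|\le Cq'.$$
So $g:=q'\circ q^{-1}$, extended by zero, is Lipschitz and comparable to $(b-|a|)_+$.

**The calibration.** Let $T_r$ be the flow of $g$. Thus $T_rq(s)=q(s+r)$, and $T_ra=a$ for $|a|\ge b$. For bounded $r$ these maps are increasing and uniformly bi-Lipschitz. Define
$$A_r(a)=\int_{-b}^a(T_ra'-a')\,da',\qquad\Theta_r(a)=\partial_rA_r(a)=\int_{-b}^ag(T_ra')\,da',$$
$$G_r(a,a')=\tfrac12(a-a')^2+A_r(a)+A_{-r}(a').$$

We have $\partial_aG=T_ra-a'$ and $\partial_{a'}G=T_{-r}a'-a$. So $G$ is constant on the curve $a'=T_ra$, and it vanishes at $(-b,-b)$. This gives the first bound below. The second follows because $\partial_rG$ vanishes on the same curve and $\partial_{a'}\partial_rG=-g(T_{-r}a')$:
$$G_r(a,a')\asymp|a'-T_ra|^2,\qquad|\partial_rG_r(a,a')|\le C|a'-T_ra|\big(g(a)+|a'-T_ra|\big). \tag{10}$$

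Let $|d|<2\rho$. The equation for $q$ says that
$$\int J(z)A_{z\cdot n}(a)\,dz=W(a)-W_o(a). \tag{11}$$
Let $K$ be the radial function supported in $B_1$ with $\nabla K=-zJ$. Since $A_r(b)=\int q(s+r)q'(s)\,ds$ and $\nabla^2d\,n=0$, integration by parts in $z$ gives
$$
\begin{gathered}
\tfrac12\int J\,(z\cdot n)A_{z\cdot n}(b)\,dz=\tfrac12\int K\,\Theta_{z\cdot n}(b)\,dz=\sigma,\\
\tfrac12\int J\,(z\cdot\nabla^2d\,z)\,\Theta_{z\cdot n}(b)\,dz=\sigma\Delta d.
\end{gathered}\tag{12}
$$

For $x'=x+\varepsilon z$ with $|z|\le1$, put
$$r=r(x,x')=\frac{d(x')-d(x)}\varepsilon,\qquad\alpha(x,x')=u(x')-T_ru(x),\qquad\mathbf G(x,x')=G_r(u(x),u(x')).$$
The function $\mathbf G$ is symmetric. In the tube we have, in $C^1$ with respect to $x$,
$$r(x,x+\varepsilon z)=z\cdot n+\tfrac\varepsilon2z\cdot\nabla^2d\,z+O(\varepsilon^2). \tag{13}$$
Define
$$\varepsilon k(x)=W_o(u(x))+\tfrac12\int_\Omega J_\varepsilon(x'-x)\,\mathbf G(x,x')\,dx'.$$
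Since $|T_ra-a|^2\le CW(a)$, we have $k\le Ce$. Therefore $\iint J_\varepsilon\alpha^2\le C\varepsilon\mathcal X$.

The group property of $T_r$ gives $|\alpha(x,x'')|\le|\alpha(x',x'')|+C|\alpha(x,x')|$. Split $z$ into a fixed number of equal steps, each lying in a ball where $J\ge c$. This yields
$$\int_{|d|<2\rho}\int_{B_1}\alpha(x,x+\varepsilon z)^2\,dz\,dx\le C\varepsilon\mathcal X. \tag{14}$$

**Proof of (i).** Let $\varrho(x,x')$ be $J_\varepsilon(x'-x)^2$, normalized to have integral one over $x'\in\Omega$. Then $\varrho+\varepsilon|\nabla_x\varrho|\le CJ_\varepsilon$. Put
$$u^*(x)=\int_\Omega\varrho(x,x')\,T_{-r(x,x')}u(x')\,dx'.$$
We have $|T_{-r}u(x')-u(x)|\le C|\alpha|$ and $\varepsilon\nabla_xT_{-r}u(x')=g(T_{-r}u(x'))\,n(x)$. Since $\int\nabla_x\varrho\,dx'=0$, it follows that
$$|u^*-u|+|\varepsilon\nabla u^*-g(u^*)n|\le C\int J_\varepsilon|\alpha|\,dx'.$$
Take $\hat u$ to be the truncation of $u^*$ to $[-b,b]$. Then (i) follows from this bound and $\int(W_o(u)+d^2W(u))\le C\varepsilon\mathcal X$.

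**Proof of (ii).** By (11), the definition of $G$, and symmetry in $(x,x')$, the first identity in (8) holds with
$$L(x,a)=\frac1\varepsilon\int J(z)\Big[\theta(x)A_{z\cdot n}(a)-\frac{\theta(x)+\theta(x+\varepsilon z)}2A_r(a)\Big]dz .$$
By (13), $L$ is uniformly Lipschitz in $a$, and clearly $L(x,-b)=0$. Taylor expansion and (12) give $L(x,b)=-\sigma(\theta'+\theta\Delta d)+O(\varepsilon)$, as required.

**Proof of (iii).** Let
$$M(x,a)=\varepsilon^{-1}\int J(z)\big[A_{z\cdot n}(a)-A_r(a)\big]dz .$$
By (11), in the tube,
$$\mu=\varepsilon^{-1}W_o'(u)+\partial_aM(x,u)+\varepsilon^{-1}\int J_\varepsilon(x'-x)\,\partial_aG_r(u(x),u(x'))\,dx'.$$
We multiply by $B\cdot\nabla u$ and integrate. The first term gives $-\varepsilon^{-1}\int W_o(u)\operatorname{div}B=O(\mathcal X)$.

By (13) and the Lipschitz continuity of $g$, both $M$ and $\nabla_xM$ are uniformly Lipschitz in $a$. Also $M(x,-b)=0$, and $M(x,b)=-\sigma\Delta d+O(\varepsilon)$ by (12). So the second term gives
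$$
\begin{aligned}
-\int\big[\operatorname{div}_x(MB)\big](x,u(x))\,dx&=-\int_{\Omega^+}\operatorname{div}\big(M(\cdot,b)B\big)+O(\|w\|_1)\\
&=\sigma\int_\Gamma\kappa\xi+O(\varepsilon+\|w\|_1).
\end{aligned}
$$

For the third term put $\partial_B=B(x)\cdot\nabla_x+B(x')\cdot\nabla_{x'}$. By symmetry, this term gives
$$\frac1{2\varepsilon}\iint J_\varepsilon\,\big(\partial_B\mathbf G-\partial_rG\;\partial_Br\big)\,dx\,dx'.$$
Since $B$ is Lipschitz, the divergence of $J_\varepsilon(x'-x)(B(x),B(x'))$ is $O(\varepsilon^{-N})$. Integrating by parts and using (10) and (14), the part containing $\partial_B\mathbf G$ is $O(\mathcal X)$. Next,
$$\partial_Br=\varepsilon^{-1}\big(\Xi(x')-\Xi(x)\big)=z\cdot Y(x)+O(\sqrt\varepsilon+|d(x)|).$$
By (10) and (7), the remainder contributes $O(\mathcal X)$. We are left with
$$\frac1{2\varepsilon}\iint J(z)\,z\cdot Y(x)\,\big[\Theta_{-r}(u(x+\varepsilon z))-\Theta_r(u(x))\big]\,dz\,dx .$$

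The reflection $z\mapsto2(z\cdot n)n-z$ reverses $z\cdot Y$ and, by (13), changes $r$ by $O(\varepsilon^2)$. So the part containing $\Theta_r(u(x))$ is $O(\varepsilon)$. Because $Y\cdot\nabla d=0$, the other part is exactly $\int Y\cdot\nabla U$, where
$$U(x)=\tfrac12\int\varepsilon^{-N}K\Big(\frac{x'-x}\varepsilon\Big)\,\Theta_{-r(x,x')}(u(x'))\,dx'.$$
Finally, $u(x')$ differs from the well nearest to $u(x)$ by at most $|\alpha|+C\omega(x)$. Hence (12) gives
$$\Big|U-\frac\sigma{2b}(u+b)\Big|\le C\Big(\varepsilon+\omega+\int_{B_1}|\alpha|\,dz\Big).$$
Now (6) and (14) give (9). ∎

*Remark.* In either case let $u=q(d/\varepsilon)$, where $q'=g(q)$ and $q(0)=0$. Then $k=0$ and $e\le C\varepsilon^{-1}\exp(-c|d|/\varepsilon)$. So $\mathcal X+\|w\|_1=O(\varepsilon)$, and (ii) gives $E_\varepsilon(u)=\sigma|\Gamma|+O(\varepsilon)$.

## 4. Geometric estimates

From now on $\delta\le1$, so $E_\varepsilon(u(t))\le C$ for a.e. $t$ by (2).

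**Proposition 3.** *There is $\gamma>0$ such that the following holds if $\|w\|_1\le\gamma$ and $\varepsilon\le\gamma^2$. With $\mathcal X_*=\mathcal X+\|w\|_*^2$,*
$$c(\mathcal X+\|w\|_1^2)\le E_\varepsilon(u)-\sigma|\Gamma|-\int\bar\mu w+C(\varepsilon+\|w\|_*^2), \tag{15}$$
$$\|w\|_1\le C(\|h\|_{L^1(\Gamma)}+\mathcal X), \tag{16}$$
$$\Big|\int_\Omega w\,\mathcal HF-\int_\Gamma hF\Big|\le C\Big(\mathcal X_*+\sqrt{\mathcal X_*\|w\|_1}\Big)\|F\|_p. \tag{17}$$

*Proof.* By Proposition 2(ii), $\mathcal X\le C$.

**Step 1: a sharp interface.** Pointwise,
$$2\varepsilon g(\hat u)\big(|\nabla\hat u|-\theta n\cdot\nabla\hat u\big)\le|\varepsilon\nabla\hat u-\theta g(\hat u)n|^2+(1-\theta^2)g(\hat u)^2\le C\big(|\Pi|^2+d^2g(\hat u)^2\big).$$
Apply the coarea formula on $\{|\hat u|<b/2\}$. We obtain a level $|a|<b/2$ such that $\tilde\chi=b\operatorname{sign}(\hat u-a)$ is in $BV$ and
$$\int(1-\theta n\cdot\tilde n)\,dP\le C\mathcal X,$$
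where $P=|\nabla\tilde\chi|$ and $\nabla\tilde\chi=\tilde nP$. Consequently
$$\int\big(|\tilde n-n|^2+d^2\big)\,dP\le C\mathcal X,\qquad P(\Omega)\le C,\qquad\|u-\tilde\chi\|_\sharp\le C\sqrt{\varepsilon\mathcal X}. \tag{18}$$
The last bound holds because $|u-\tilde\chi|\le C\omega$.

Put
$$\tilde w=\tilde\chi-\chi,\qquad \tilde h=\int\theta\tilde w\,ds,\qquad \ell=\|\tilde w\|_1\le C\gamma,\qquad I=\int|d||\tilde w| .$$
In the tube, $|\nabla_y\tilde w|\le C|\tilde n-n|P$ as measures.

**Step 2: normal slices.** Call $y\in\Gamma$ *good* if $\tilde\chi(y,\cdot)$ is nondecreasing on $(-\rho,\rho)$. Every other slice has a downward jump. By slicing and (18), the set of bad $y$ has measure at most $C\mathcal X$. On a good slice, $\tilde w$ has one sign and is supported on an interval with endpoint $0$. Hence
$$\ell\le C(\|\tilde h\|_1+\mathcal X+I). \tag{19}$$

Let
$$\iota(y)=\int_{-\rho}^\rho|s||\tilde w|\,ds=-\int_{-\rho}^\rho s\tilde w\,ds .$$
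Its total variation is at most $C\int|d||\tilde n-n|\,dP\le C\mathcal X$. By Sobolev's inequality, $\|\iota\|_{N/(N-1)}\le C(\mathcal X+\|\iota\|_1)$.

On good slices $\sqrt\iota\le C\int|\tilde w|\,ds$. Using Cauchy–Schwarz on the bad slices, we get $\int_\Gamma\sqrt\iota\le C(\ell+\sqrt{\ell\mathcal X})$. Interpolating $L^1$ between $L^{1/2}$ and $L^{N/(N-1)}$ gives, for every $\eta>0$,
$$\|\iota\|_1\le\eta\mathcal X+C_\eta(\ell^2+\ell\mathcal X).$$
For small $\gamma$, the relative isoperimetric inequality in the components of $\{|d|>\rho\}$ gives $\int_{|d|>\rho}|\tilde w|\le C\ell^{1/N}\mathcal X$. Thus
$$I\le\eta\mathcal X+C_\eta(\ell^2+\ell^{1/N}\mathcal X). \tag{20}$$
Insert (20) with $\eta=1$ into (19). For small $\gamma$ we get $\ell\le C(\|\tilde h\|_1+\mathcal X)$. With (18), this proves (16).

**Step 3: coercivity.** The last bound implies $\ell^2\le C(\|\tilde h\|_1^2+\ell\mathcal X)$. By (18), the total variation of $\tilde h$ is at most $C\sqrt{\mathcal X}$. Since $BV(\Gamma)$ embeds compactly in $L^1(\Gamma)$, Ehrling's lemma gives
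$$\|\tilde h\|_1\le\eta'\sqrt{\mathcal X}+C_{\eta'}\|\tilde w\|_* .$$
Choose $\eta$ in (20), then $\eta'$, then $\gamma$. For any prescribed $\eta>0$ we obtain
$$I+\ell^2\le2\eta\mathcal X+C_\eta(\|w\|_*^2+\varepsilon). \tag{21}$$

The condition $2b\bar\mu=\sigma\kappa$ gives $|\bar\mu+\frac\sigma{2b}\operatorname{div}(\theta n)|\le C|d|$. So Proposition 2(ii) yields
$$E_\varepsilon(u)-\sigma|\Gamma|-\int\bar\mu w\ge\mathcal X-CI-C\sqrt{\varepsilon\mathcal X}.$$
Together with (21) for a small $\eta$, this proves (15).

**Step 4: harmonic test functions.** By (4) and (18), it suffices to prove (17) with $\tilde w,\tilde h$ on the left. We have
$$\int\tilde w\,\mathcal HF-\int_\Gamma\tilde hF=\int\Big(1-\frac\theta j\Big)\tilde w\,\mathcal HF\,dx+\int\theta(s)\int_\Gamma\tilde w\,(H_sF-F)\,dy\,ds .$$
By (5), this is bounded by $C\|F\|_p$ times
$$\int|d|^{3/4}|\tilde w|+\int|d|^{3/4}|\tilde n-n|\,dP\le C\int|d|^{1/2}|\tilde w|+C\mathcal X+\int|d|^{3/2}dP .$$
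Since $d=0$ on $\Gamma$, Step 1 gives
$$\int|d|^{3/2}dP\le C\mathcal X+\int|d|^{3/2}\theta n\cdot\nabla\tilde w\le C\mathcal X+C\int|d|^{1/2}|\tilde w| .$$
Finally, $\int|d|^{1/2}|\tilde w|\le\sqrt{I\ell}$, where $I\le C\mathcal X_*$ by (21) and $\ell\le\|w\|_1+C\mathcal X$. ∎

## 5. The error equations

The function $t\mapsto\|w(t)\|_1$ is continuous. Let $[0,T_*]\subset[0,T]$ be the maximal interval on which it is at most $\gamma$. We work at a.e. time in this interval. Put
$$V=v-\bar v,\qquad\lambda=\mu-\bar\mu,\qquad D=\int m(u)|\nabla\lambda|^2,$$
$$\mathcal Y=\mathcal X+\|w\|_*^2+\|V\|_2^2,\qquad\mathcal R=\mathcal Y+\|w\|_1,\qquad\mathcal Q=\mathcal R+\sqrt{\mathcal RD}+\varepsilon^{2/N}D .$$
By Proposition 2(i), $\|w\|_2^2\le C\mathcal R$.

In the local case let $\lambda^\flat=\lambda$. In the nonlocal case let $\lambda^\flat$ be the truncation of $\lambda$ to $[-1/\varepsilon,1/\varepsilon]$. The next lemma handles the degenerate mobility without any separation property.

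**Lemma 4.** *We have*
$$\|\nabla\lambda^\flat\|_2^2\le CD,\qquad\int\big(m(u)|\nabla(\lambda-\lambda^\flat)|+|\lambda-\lambda^\flat||\nabla u|\big)\le C\mathcal Q .$$

*Proof.* Only the nonlocal case needs an argument. There $|f'(u)-\varepsilon\mu|\le1$. Outside $S=\{\varepsilon|\lambda|>1\}$ we thus have $|f'(u)|\le3$, and so $m(u)\ge c$. This proves the first bound.

Let $S'=\{\varepsilon|\lambda|>1/2\}$. The identity $\varepsilon\mu=W'(u)+\int J_\varepsilon\,(u(x)-u(x'))\,dx'$ shows that $\varepsilon e\ge c$ on $S'$. Hence $|S'|\le C\varepsilon$. Apply the Sobolev–Poincaré inequality to $(|\lambda^\flat|-\frac1{2\varepsilon})_+$, which vanishes outside $S'$. It gives
$$\varepsilon^{-2}|S|\le C|S'|^{2/N}\|\nabla\lambda^\flat\|_2^2\le C\varepsilon^{2/N}D .$$

On the torus $a_\varepsilon=1$. In a domain, $a_\varepsilon\ge\frac12-C\varepsilon$ and $\beta<2$. In both cases $f''(u)-1+a_\varepsilon\ge c/(1-u^2)$. Differentiating the formula for $\mu$ gives
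$$|\nabla u|\le C(1-u^2)(\varepsilon|\nabla\lambda|+\varepsilon^{-1}).$$
Also $\varepsilon|\lambda|\le C(1+|f'(u)|)\le C(1-u^2)^{-1/2}$. So the integrand in the lemma is at most $C\,1_S(\sqrt{m(u)}|\nabla\lambda|+\varepsilon^{-2})$. Its integral is at most $C\sqrt{\varepsilon D}+C\varepsilon^{2/N}D$. ∎

**Lemma 5** (linearized Gibbs–Thomson law). *If $\gamma$ is small, then for all $\xi\in C^{3/2}\cap H^2(\Gamma)$,*
$$2b\int_\Gamma\lambda^\flat\xi=-\frac\sigma{2b}\int_\Gamma h\,\Delta_\Gamma\xi+O\big(\mathcal Q\|\xi\|_{C^{3/2}}+\mathcal X\|\Delta_\Gamma\xi\|_2\big).$$

*Proof.* Normalize $\|\xi\|_{C^{3/2}}\le1$. By Lemma 4,
$$\int\mu B\cdot\nabla u=2b\int_\Gamma(\bar\mu+\lambda^\flat)\xi-\int w\operatorname{div}\big((\bar\mu+\lambda^\flat)B\big)+O(\mathcal Q).$$
Let $\lambda_0$ be the mean of $\lambda^\flat$ over $\Gamma$. Since $\|\lambda^\flat-\lambda_0\|_{H^1}\le C\sqrt D$, the volume integral on the right is $O(\mathcal Q+\gamma|\lambda_0|)$.

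Proposition 2(iii) and $2b\bar\mu=\sigma\kappa$ now give the claim with the extra error $O(\gamma|\lambda_0|)$. Taking $\xi=1$ and $\gamma$ small shows that $|\lambda_0|\le C\mathcal Q$. ∎

Let $\Psi$ and $Z$ be uniformly Lipschitz in space, with time derivatives in $L^2$. Suppose that $Z$ is solenoidal and vanishes on $\partial\Omega$. These are admissible test functions, by mollification in time.

Lemma 4 and the bound $|m(u)-\bar m|\le C|w|$ give
$$\|m(u)\nabla\mu-\bar m\nabla\bar\mu-\bar m\nabla\lambda^\flat\|_1+\|uv-\chi\bar v-\chi V\|_1\le C\mathcal Q,$$
$$\int(u\nabla\mu-\chi\nabla\bar\mu)\cdot Z=\int\chi\nabla\lambda^\flat\cdot Z+O(\mathcal Q\|Z\|_\infty).$$
In the second line we integrated $u\nabla(\lambda-\lambda^\flat)\cdot Z$ by parts. Subtracting (3) from (1) therefore yields

$$
\begin{aligned}
\frac d{dt}\int(w\Psi+V\cdot Z)={}&\int w\,\partial_t\Psi-\int\nabla\lambda^\flat\cdot(\bar m\nabla\Psi+\chi Z)-\nu\int\nabla V:\nabla Z\\
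&+\int V\cdot\big(\partial_tZ+(\nabla Z+\nabla Z^T)\bar v+\chi\nabla\Psi\big)\\
&+O\big(\mathcal Q\,(\|\Psi\|_{\rm Lip}+\|Z\|_{\rm Lip})\big).
\end{aligned}\tag{22}
$$

## 6. The relative energy estimate

Set $\mathcal A(t)=\delta+\int_0^t\|w\|_1$.

**Lemma 6.** *For $t\le T_*$,*
$$\operatorname*{ess\,sup}_{[0,t]}\big(\mathcal Y+\|w\|_1^2\big)+\int_0^t\big(D+\|\nabla V\|_2^2+\mathcal Q\big)\le C\mathcal A(t).$$

*Proof.* The first equation in (3) means
$$2b\int_\Gamma\zeta\,\partial_td=\int(\chi\bar v-\bar m\nabla\bar\mu)\cdot\nabla\zeta\qquad\text{for all }\zeta\in H^1. \tag{23}$$
Take $\zeta=\bar\mu$ and test the momentum equation with $\bar v$. This shows that $\frac12\|\bar v\|_2^2+\sigma|\Gamma|$ decreases at the rate $\bar m\|\nabla\bar\mu\|_2^2+\nu\|\nabla\bar v\|_2^2$. The dissipation rate in (2) exceeds this rate by
$$D+\nu\|\nabla V\|_2^2+2\bar m\int\nabla\lambda^\flat\cdot\nabla\bar\mu+2\nu\int\nabla V:\nabla\bar v+O(\mathcal Q).$$

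The relative energy
$$\mathcal E=\tfrac12\|V\|_2^2+E_\varepsilon(u)-\sigma|\Gamma|-\int\bar\mu w$$
is the difference of the two total energies, minus $\int(w\bar\mu+V\cdot\bar v)$. Apply (22) with $(\Psi,Z)=(\bar\mu,\bar v)$. The terms linear in $V$ cancel by the limit momentum equation. By (23), the terms linear in $\lambda^\flat$ sum to $2b\int_\Gamma\lambda^\flat\partial_td$, which is $O(\mathcal Q)$ by Lemma 5. Thus, for a.e. $t$,
$$\mathcal E(t)+\int_0^t\big(D+\nu\|\nabla V\|_2^2\big)\le C\delta+C\int_0^t\mathcal Q .$$

Next, $\partial_tw$ is the divergence of a flux with $L^1$ norm at most $C(\|V\|_2+\|w\|_1+\sqrt D)$. So $\|w\|_*$ is absolutely continuous and $\frac d{dt}\|w\|_*^2\le C\mathcal Q$. With (15) we obtain
$$\mathcal Y(t)+\|w(t)\|_1^2+\int_0^t\big(D+\|\nabla V\|_2^2\big)\le C\delta+C\int_0^t\mathcal Q .$$
For small $\varepsilon$ we have $C\mathcal Q\le\frac12D+C'(\mathcal Y+\|w\|_1)$. Gronwall's lemma completes the proof. ∎

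## 7. The duality estimate

It remains to show that $\mathcal A(T_*)\le C\delta$. We first construct the test functions.

**Lemma 7.** *Let $t_1\le T$ and $\varphi\in L^p(0,t_1;L^p(\Gamma_t))$. There are admissible test functions $\Psi,Z$ vanishing at $t_1$, and functions $\xi$ on $\Gamma_t$ and $R$ on $\Omega$, such that*
$$-\int(\bar m\nabla\Psi+\chi Z)\cdot\nabla\zeta=2b\int_\Gamma\xi\zeta\qquad\text{for all }\zeta\in H^1, \tag{24}$$
$$\partial_tZ+\nu\Delta Z+(\nabla Z+\nabla Z^T)\bar v+\chi\nabla\Psi\quad\text{is a gradient}, \tag{25}$$
$$\partial_t\Psi=\mathcal H\Big(\varphi+\frac\sigma{2b}\Delta_\Gamma\xi\Big)+R. \tag{26}$$
*With $C$ independent of $t_1$,*
$$\sup_t\big(\|\Psi\|_{\rm Lip}+\|Z\|_{\rm Lip}+\|\xi\|_{C^{3/2}}+\|R\|_\infty\big)+\|\Delta_\Gamma\xi\|_{L^pL^p}\le C\|\varphi\|_{L^pL^p}.$$
*In the fluid-free case, $Z=0$ and (25) is omitted.*

*Proof.* Let $\mathcal N$ be the Neumann (or periodic) Green function of $-\Delta$. Define
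$$\mathcal PZ(x)=-\bar m^{-1}\int_\Omega\chi Z\cdot\nabla_{x'}\mathcal N(x,x')\,dx'.$$
Then $\mathcal P$ maps $L^p$ to $W^{1,p}$, and $\int(\bar m\nabla\mathcal PZ+\chi Z)\cdot\nabla\zeta=0$ for all $\zeta\in H^1$.

If $Z$ is solenoidal with zero normal trace, then $\mathcal PZ$ is harmonic off $\Gamma$ and equals $\mathcal H(\mathcal PZ|_\Gamma)$. If also $Z\in C^1$, then $\mathcal PZ$ is the single-layer potential with density $2b\bar m^{-1}Z\cdot n$. Single-layer potentials with Hölder densities are Lipschitz, so $\|\mathcal PZ\|_{\rm Lip}\le C\|Z\|_{C^1}$.

Let $\mathbb E$ be the space of solenoidal $Z\in W^{1,p}(0,t_1;L^p)\cap L^p(0,t_1;W^{2,p})$ that vanish on $\partial\Omega$ and at $t_1$. Write $\|Z\|_{(t)}$ for the corresponding norm on $(t,t_1)$. Identify the surfaces $\Gamma_t$ by their normal flow, and let $\partial_t^\circ$ be the time derivative along that flow.

Given $Z\in\mathbb E$, solve
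$$\partial_t^\circ\psi+\frac{\sigma\bar m}{4b^2}\Delta_\Gamma\Lambda\psi=\varphi-(\mathcal P\partial_tZ)|_\Gamma,\qquad\psi(t_1)=0 .$$
After time reversal this is a third-order parabolic equation of the type described in Section 2. Put
$$\Psi=\mathcal H\psi+\mathcal PZ,\qquad\xi=-\frac{\bar m}{2b}\Lambda\psi .$$
Then (24) holds. Maximal regularity and the embedding $W^{2-3/p,p}(\Gamma)\subset C^{3/2}$ give
$$\|\Psi(t)\|_{\rm Lip}+\|Z(t)\|_{C^1}+\|\xi(t)\|_{C^{3/2}}+\|\Delta_\Gamma\xi\|_{L^p(t,t_1;L^p)}\le C\big(\|\varphi\|_{L^pL^p}+\|Z\|_{(t)}\big). \tag{27}$$

Let $Z'\in\mathbb E$ solve the backward Stokes system with forcing $(\nabla Z+\nabla Z^T)\bar v+\chi\nabla\Psi$. By (27),
$$\|Z'\|_{(t)}^p\le C\int_t^{t_1}\big(\|\varphi\|_{L^pL^p}^p+\|Z\|_{(t')}^p\big)\,dt'.$$
So the $i$-th power of the linear part of the affine map $Z\mapsto Z'$ has norm at most $((CT)^i/i!)^{1/p}$. The map therefore has a fixed point with $\|Z\|_{(0)}\le C\|\varphi\|_{L^pL^p}$. This fixed point satisfies (25).

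It remains to check (26). For smooth $\psi$, the function $\partial_t(\mathcal H\psi)$ is harmonic in each phase, with one-sided boundary values $\partial_t^\circ\psi+\partial_td\;\partial_n\mathcal H\psi$. It has no singular part, because $\mathcal H\psi$ is continuous across $\Gamma$. By the maximum principle and the Schauder bound,
$$\|\partial_t(\mathcal H\psi)-\mathcal H\partial_t^\circ\psi\|_\infty\le C\|\psi\|_{C^{3/2}}.$$
This extends to our $\psi$ by density. Similarly,
$$\partial_t(\mathcal PZ)-\mathcal P\partial_tZ=-\frac{2b}{\bar m}\int_\Gamma\partial_td\;Z\cdot\nabla_{x'}\mathcal N(x,y)\,dy .$$
Up to a smooth kernel, this is a first derivative of a single-layer potential, so it is bounded by $C\|Z\|_{C^1}$. Adding the two formulas and using the equation for $\psi$ gives (26), with the stated bound on $R$. ∎

### Proof of Theorem 1

Fix $t_1\le T_*$ and $\tau\in(0,1]$, and let $t_0=(t_1-\tau)_+$. Apply Lemma 7 with
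$$\varphi=1_{(t_0,t_1)}\operatorname{sign}h,\qquad\text{so that}\quad\|\varphi\|_{L^pL^p}\le C\tau^{1/p}.$$
Inserting (24)–(26) into (22) gives
$$\frac d{dt}\int(w\Psi+V\cdot Z)=\int w\,\mathcal H\Big(\varphi+\frac\sigma{2b}\Delta_\Gamma\xi\Big)+2b\int_\Gamma\lambda^\flat\xi+O(\tau^{1/p}\mathcal Q).$$
Apply (17) to the first term and Lemma 5 to the second. The two terms containing $\int_\Gamma h\,\Delta_\Gamma\xi$ cancel, which leaves
$$\frac d{dt}\int(w\Psi+V\cdot Z)=\int_\Gamma h\varphi+O\Big(\tau^{1/p}\mathcal Q+\sqrt{\mathcal Y\mathcal R}\,\big(\|\varphi\|_p+\|\Delta_\Gamma\xi\|_p\big)\Big).$$

Integrate over $(0,t_1)$. The boundary term vanishes at $t_1$ and is $O(\tau^{1/p}\delta)$ at $0$. By Lemma 6,
$$\int_0^{t_1}\mathcal Q\le C\mathcal A(t_1),\qquad\int_0^{t_1}\mathcal Y\mathcal R\le C\mathcal A(t_1)^2 .$$
Cauchy–Schwarz in time now gives $\int_{t_0}^{t_1}\|h\|_{L^1(\Gamma)}\le C\tau^{1/p}\mathcal A(t_1)$. By (16) and Lemma 6,
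$$\mathcal A(t_1)-\mathcal A(t_0)\le C_1\tau^{1/p}\mathcal A(t_1).$$

Choose $\tau$ with $C_1\tau^{1/p}\le\frac12$. Then $\mathcal A(t_1)\le2\mathcal A((t_1-\tau)_+)$ for every $t_1\le T_*$, and hence
$$\mathcal A(T_*)\le2^{1+T/\tau}\delta .$$
Lemma 6 gives $\|w\|_1\le C\sqrt\delta$ on $[0,T_*]$. For small $\delta_0$ this is less than $\gamma$, so $T_*=T$. The main estimate is now Lemma 6, and the convergence of the energy follows from Proposition 2(ii).

For the lower bound, let $\Phi(a)=\int_{-b}^ag$. Integration by parts gives
$$\int\theta n\cdot\nabla\Phi(\hat u)=\Phi(b)|\Gamma|+O(\sqrt\delta).$$
By Proposition 2(i), the left side is at most
$$C\varepsilon^{-1}\int\big(g(\hat u)^2+|\Pi|^2\big)\le C\varepsilon^{-1}\|w\|_1+C\mathcal X .$$
Since $\mathcal X\le C\delta$, we get $\|w\|_1\ge c\varepsilon$ for small $\delta_0$.

In the fluid-free case the same proof applies with $V=Z=0$. ∎
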